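\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools,indentfirst}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=20mm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}{Remark}[section]
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\n}{\mathbf n}
\newcommand{\gh}{\mathfrak g}
\newcommand{\U}{\mathcal U}
\newcommand{\C}{\mathcal C}
\newcommand{\e}{\mathrm e}
\newcommand{\one}{\mathbf 1}
\newcommand{\Av}{\mathrm{Av}}
\newcommand{\supp}{\mathrm{supp}}
\allowdisplaybreaks

\begin{document}

\begin{center}
{\LARGE Sharp Decay of Correlations for Long-Range Ising Models\\[2mm] Away from the Critical Point}
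\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study the Ising model on $\Z^d$, $d\geq 2$, with interaction $J_{xy}=J/|x-y|^\alpha$, $J>0$ and $\alpha>d$. At every point of the $(\beta,h)$-plane other than the critical one, we prove that the susceptibility $\chi$ of the plus state is finite and that the truncated two-point function is asymptotic to $\beta\chi^2J_{xy}$. In the ordered phase, an upper bound of order $J_{xy}$ was known only at low temperatures. For $h\neq0$, the result confirms a conjecture of Iagolnitzer and Souillard. The proof also applies in dimension one, except for a bounded range of $\beta$ when $\alpha=2$ and $h=0$.
\end{abstract}

\section{Introduction}

Away from a critical point, the truncated correlations of a ferromagnet in a pure phase are expected to decay as fast as the interaction permits. For the nearest-neighbor Ising model this means exponential decay, which was proved by Lebowitz and Penrose \cite{LP68} for $h\neq0$, by Aizenman, Barsky and Fern\'andez \cite{ABF} for $\beta<\beta_c$, and by Duminil-Copin, Goswami and Raoufi \cite{DGR} for $\beta>\beta_c$. Gunaratnam, Panagiotis, Panis and Severo \cite{GPPS} recently gave a simpler proof of the last result. Both proofs for $\beta>\beta_c$ rest on a coarse-graining that uses the finite range of the interaction.

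When the interaction is a power law, Iagolnitzer and Souillard \cite{IS} showed that the truncated two-point function is at least a constant times $J_{xy}$. Matching upper bounds in the ordered phase have come from cluster expansions for the disconnected contours of Fr\"ohlich and Spencer \cite{FS}. In dimension one, they are due to Imbrie \cite{Imbrie} for $\alpha=2$ and to Bissacot and Corsini \cite{BC} for $1<\alpha\leq2$. For $d\geq2$, Affonso, Bissacot, Maia, Rodrigues and Welsch \cite{ABMRW}, using the contours of \cite{ABEH,ABM}, proved that
\begin{equation}\label{old}
\langle\sigma_x;\sigma_y\rangle^+_{\beta}\leq c(\alpha,d,\beta)J_{xy}\qquad\text{for $\beta$ large enough}.
\end{equation}
These methods need the expansion to converge, and they give no information near $\beta_c$.

We remove the restriction on the temperature, allow any constant field, and find the exact asymptotics. Let
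\[
\chi=\chi(\beta,h)\coloneqq\sum_{x\in\Z^d}\langle\sigma_0;\sigma_x\rangle^+_{\beta,h}
\]
be the susceptibility of the plus state (see Section \ref{model} for the definitions). Our main result is Theorem \ref{main}. In the multidimensional case it reads as follows.

\begin{theorem*}
Let $d\geq2$, $\alpha>d$, $\beta>0$ and $h\in\mathbb R$, with $(\beta,h)\neq(\beta_c,0)$. Then $0<\chi<\infty$ and
\[
\lim_{|x|\to\infty}\frac{\langle\sigma_0;\sigma_x\rangle^+_{\beta,h}}{J_{0x}}=\beta\chi^2 .
\]
\end{theorem*}

In particular, \eqref{old} holds for every $\beta>\beta_c$. The asymptotics extends to all local functions. We write $\tau_xg$ for the translate of $g$ by $x$.

\begin{corollary}\label{local}
Under the hypotheses of Theorem \ref{main}, let $f$ and $g$ be local functions. The series $\chi(f)\coloneqq\sum_u\langle f;\sigma_u\rangle^+_{\beta,h}$ converges absolutely, and
\[
\lim_{|x|\to\infty}\frac{\langle f;\tau_xg\rangle^+_{\beta,h}}{J_{0x}}=\beta\,\chi(f)\,\chi(g).
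\]
\end{corollary}

The theorem was already known in one region of the $(\beta,h)$-plane, namely $h=0$ and $\beta<\beta_c$. There it is due to Newman and Spohn \cite{NS}, with an extension to random-cluster models by Aoun \cite{Aoun}, and we quote it from these works. For $h\neq0$, Iagolnitzer and Souillard \cite{IS} obtained decay of order $J_{xy}$ for large fields and conjectured it for all nonzero fields; see also the account in \cite{ABMRW}. The theorem settles this conjecture. For $h=0$ and $\beta>\beta_c$, to our knowledge, the finiteness of $\chi$ was open outside the low-temperature regime, and the existence of the limit was open at every temperature.

The critical point has to be excluded: if the spontaneous magnetization vanishes there, the limit is infinite (Remark \ref{critical}). In dimension one the theorem holds as stated for $\alpha\neq2$. For $\alpha=2$ and $h=0$ we prove it in the ordered phase only for large $\beta$. Some restriction is necessary in that case, since Imbrie and Newman \cite{IN} found an intermediate ordered phase with slower decay when the nearest-neighbor coupling is large.

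The proof uses the random current representation \cite{GHS,Aizenman}, and has three steps. First, we show that the cluster of the ghost vertex in the sourceless double current rarely misses a large box. This follows from a large deviation bound of surface order, valid for all $\beta>\beta_c$. Its starting point is the differential inequality of Lebowitz and Pfister \cite{LPf}, also used by Bodineau \cite{Bodineau}; we integrate it along a line in the temperature--field plane. Second, since the interaction has a polynomial lower bound, any other cluster then has a contact with the ghost cluster that is almost proportional to its volume. An exponential form of the argument of Aizenman, Kesten and Newman \cite{AKN} shows that this is unlikely for large clusters. Contacts with the infinite cluster play a similar role in Bernoulli percolation; see \cite{DERST}. Third, a self-improving inequality gives the summability of correlations, and we show that they are carried by a single long edge, which is the mechanism found in \cite{NS,Aoun} at high temperature.

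The paper is organized as follows. Section 2 introduces the model and the currents and carries out the first two steps. Section 3 contains the third step and the proofs of Theorem \ref{main} and Corollary \ref{local}. Section 4 lists what remains open.

\section{Finite Clusters of the Double Current}

\subsection{The Model and Currents}\label{model}

Let $d\geq1$ and $\alpha>d$. We consider any symmetric, translation-invariant interaction with $J_{xx}=0$ and
\begin{equation}\label{interaction}
J_{xy}>0\quad\text{for }x\neq y,\qquad \lim_{|x|\to\infty}|x|^\alpha J_{0x}=J\in(0,\infty),
\end{equation}
where $|\cdot|$ is a norm. We write $\|\cdot\|$ for the supremum norm and $B_R\coloneqq\{x\in\Z^d:\|x\|\leq R\}$. The letters $c,C$ denote positive constants that may depend on $d$, on the interaction, and on $\beta$ and $h$. By \eqref{interaction}, $c\|x\|^{-\alpha}\leq J_{0x}\leq C\|x\|^{-\alpha}$ for $x\neq0$, and $J_{0,x+y}/J_{0x}\to1$ as $|x|\to\infty$ for each fixed $y$.

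For a finite set $\Lambda\Subset\Z^d$ and $\sigma\in\{-1,1\}^{\Z^d}$ equal to $+1$ outside $\Lambda$, let
\[
H^+_{\Lambda,h}(\sigma)\coloneqq-\sum_{\{x,y\}\cap\Lambda\neq\emptyset}J_{xy}\sigma_x\sigma_y-h\sum_{x\in\Lambda}\sigma_x,
\]
where each unordered pair is counted once. The measure with weights $\exp(-\beta H^+_{\Lambda,h})$ is denoted by $\mu_\Lambda$, and its expectation by $\langle\cdot\rangle_\Lambda$. As $\Lambda\uparrow\Z^d$, along the finite sets ordered by inclusion, it converges to the plus state $\mu$, with expectation $\langle\cdot\rangle=\langle\cdot\rangle^+_{\beta,h}$. We put $\langle f;g\rangle\coloneqq\langle fg\rangle-\langle f\rangle\langle g\rangle$ and $\sigma_A\coloneqq\prod_{x\in A}\sigma_x$, and
\[
m(\beta,h)\coloneqq\langle\sigma_0\rangle^+_{\beta,h},\qquad m^*(\beta)\coloneqq m(\beta,0),\qquad\beta_c\coloneqq\inf\{\beta:m^*(\beta)>0\}.
\]
For $h\neq0$ the Gibbs state is unique \cite{LML}, so a spin flip reduces $h<0$ to $h>0$. From now on $h\geq0$.

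We use the Griffiths and FKG inequalities, the right-continuity of $m(\beta,\cdot)$, and the fact that $\mu$ is translation invariant and extremal, hence mixing; see \cite{FV}. We also need two further results. The first is an inequality of Lebowitz \cite{Leb77}. If $\langle\cdot\rangle$ and $\langle\cdot\rangle'$ are finite Ising models with the same nonnegative couplings, and their fields satisfy $|h'_x|\leq h_x$ for all $x$, then
\begin{equation}\label{lebowitz}
\langle\sigma_x\sigma_y\rangle-\langle\sigma_x\sigma_y\rangle'\geq\big|\langle\sigma_x\rangle\langle\sigma_y\rangle'-\langle\sigma_y\rangle\langle\sigma_x\rangle'\big|.
\end{equation}
The second is a theorem of Raoufi \cite[Corollary 1]{Raoufi}. For every ferromagnetic, translation-invariant, irreducible and summable interaction on $\Z^d$,
\begin{equation}\label{raoufi}
\beta\mapsto m^*(\beta)\ \text{ is continuous on }(\beta_c,\infty).
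\end{equation}

Add to $\Lambda$ a \emph{ghost vertex} $\gh$, and give the \emph{edges}, that is, the pairs in $\Lambda\cup\{\gh\}$, the couplings
\[
K_{xy}\coloneqq\beta J_{xy},\qquad K_{x\gh}\coloneqq\beta h+\beta\sum_{y\notin\Lambda}J_{xy}\qquad(x,y\in\Lambda).
\]
A \emph{current} $\n$ on a set of edges $E$ assigns a nonnegative integer to each $e\in E$. Its weight is $w(\n)\coloneqq\prod_eK_e^{\n_e}/\n_e!$. Its set of \emph{sources} $\partial\n$ consists of the $x\in\Lambda$ for which $\sum_{e\ni x}\n_e$ is odd. Let $Z_E(A)\coloneqq\sum_{\partial\n=A}w(\n)$, omitting $E$ when it is the set of all edges. Then $\langle\sigma_A\rangle_\Lambda=Z(A)/Z(\emptyset)$. As a set of sources, $xy$ stands for $\{x\}\triangle\{y\}$.

Given two currents, an edge is \emph{open} if $\n_1+\n_2$ is positive on it. The \emph{clusters} are the connected components of the graph of open edges, and $\C_x$ is the cluster of $x$. Let
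\[
\U\coloneqq\{x\in\Lambda:\gh\notin\C_x\}.
\]
Let $\mathcal F_B$ be the event that every cluster not containing $\gh$ has an even number of points in $B$. The switching lemma \cite{GHS,Aizenman} states that, for every nonnegative function $F$,
\begin{equation}\label{switch}
\sum_{\substack{\partial\n_1=A\triangle B\\\partial\n_2=B}}w(\n_1)w(\n_2)F(\n_1+\n_2)=\sum_{\substack{\partial\n_1=A\\\partial\n_2=\emptyset}}w(\n_1)w(\n_2)F(\n_1+\n_2)\one_{\mathcal F_B}.
\end{equation}

The \emph{double current} $\PP_\Lambda$ is the law of two independent sourceless currents, each sampled with probability proportional to $w$. Given the parities of both currents on all edges, the edges are independent. An edge on which one of the currents is odd is open, and any other edge $e$ is closed with probability $(\cosh K_e)^{-2}$.

For $S\subset\Lambda$, let $G_S(x,y)$ be the two-point function of the model that keeps only the couplings $K_e$ with $e\subset S$. We set $G_S(x,y)=0$ unless $x,y\in S$. Finally, let
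\[
q_\Lambda(x,y)\coloneqq\PP_\Lambda(x\in\U,\ y\in\C_x)^{1/2}.
\]
The next lemma collects known facts. The conditioning on $\U$ is as in \cite{AF,ABF}, and the identification of the law of $\xi$ in its proof is due to Lis \cite{Lis}.

\begin{lemma}\label{basic}
For arbitrary nonnegative couplings, $x,y\in\Lambda$ and $B\subset\Lambda$:
\begin{enumerate}[(a)]
\item $\PP_\Lambda(x\in\U)=1-\langle\sigma_x\rangle_\Lambda^2$.
\item $\langle\sigma_x;\sigma_y\rangle_\Lambda=\EE_\Lambda[G_\U(x,y)]$ and $q_\Lambda(x,y)^2=\EE_\Lambda[G_\U(x,y)^2]$. Hence $0\leq\langle\sigma_x;\sigma_y\rangle_\Lambda\leq q_\Lambda(x,y)$.
\item $\PP_\Lambda(\{x,y\}\text{ open})\leq2K_{xy}$ and $\PP_\Lambda(x\in\U,\ \{x,y\}\text{ open})\leq2K_{xy}\langle\sigma_x;\sigma_y\rangle_\Lambda$.
\item $\PP_\Lambda(B\subset\U)\leq2\,\mu_\Lambda\otimes\mu_\Lambda\big(\sum_{u\in B}\sigma_u\sigma'_u\leq0\big)$.
\end{enumerate}
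\end{lemma}

\begin{proof}
By \eqref{switch}, $\PP_\Lambda(\mathcal F_A)=\langle\sigma_A\rangle_\Lambda^2$, which gives (a).

The event $\{\U=S\}$ depends only on the edges not contained in $S$, and it forces all edges leaving $S$ to be closed. Conditionally on it, the currents inside $S$ are therefore two independent sourceless currents on $S$. This gives the formula for $q_\Lambda^2$. By \eqref{switch} again,
\[
\langle\sigma_x;\sigma_y\rangle_\Lambda=Z(\emptyset)^{-2}\sum_{\partial\n_1=xy,\ \partial\n_2=\emptyset}w(\n_1)w(\n_2)\one_{\{y\in\U\}}.
\]
In this sum $y\in\U$ implies $x\in\C_y$. The terms with $\U=S$ add up to $\PP_\Lambda(\U=S)G_S(x,y)$, proving (b).

For a sourceless current, the mean of $\n_{xy}$ is $K_{xy}$ times the two-point function of the corresponding model. Applying this in the full graph, and then in $S$ conditionally on $\U=S$, we get (c).

For (d), give the cluster of $\gh$ the sign $+1$ and the other clusters independent uniform signs. Let $\xi_u$ be the sign of $\C_u$. The mean of $\prod_{u\in A}\xi_u$ is $\PP_\Lambda(\mathcal F_A)=\langle\sigma_A\rangle_\Lambda^2$ for every $A$, so $\xi$ has the law of $\sigma\sigma'$. Given currents with $B\subset\U$, the sum $\sum_{u\in B}\xi_u$ is symmetric, so it is nonpositive with probability at least $1/2$.
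\end{proof}

\subsection{Large Deviations in the Ordered Phase}

For a finite set $A$, let $F_A\coloneqq\sum_{x\in A,\,y\notin A}J_{xy}$ be its surface energy. For an integer $R\geq1$, put $L\coloneqq2R+1$ and
\[
\rho_R\coloneqq\frac1{2L}\sum_{0<\|z\|\leq L}\|z\|J_{0z}.
\]
Since the interaction is summable, $\rho_R\to0$. Up to constants depending only on $d$ and on the interaction, $\rho_R|B_R|$ has the order of the surface energy of a box:
\begin{equation}\label{regimes}
\rho_R|B_R|\approx\begin{cases}R^{2d-\alpha}&\text{if }d<\alpha<d+1,\\R^{d-1}\log R&\text{if }\alpha=d+1,\\R^{d-1}&\text{if }\alpha>d+1.\end{cases}
\end{equation}

\begin{lemma}\label{iso}
For every finitely supported $u:\Z^d\to[0,\infty)$,
\[
\sum_{\{x,y\}}J_{xy}|u_x-u_y|\geq\rho_R\sum_{x\in B_R}u_x.
\]
\end{lemma}

\begin{proof}
Let $A$ be finite and $0<\|z\|\leq L$. Each progression $y+\Z z$ has at most $\lceil L/\|z\|\rceil\leq2L/\|z\|$ points in $B_R$. If it meets $A$, it contains a point $x\in A$ with $x+z\notin A$. Thus there are at least $|A\cap B_R|\,\|z\|/(2L)$ such points $x$. Multiplying by $J_{0z}$ and summing over $z$ gives $F_A\geq\rho_R|A\cap B_R|$. Apply this to $A=\{u>s\}$ and integrate over $s>0$.
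\end{proof}

Write $M_D\coloneqq\sum_{x\in D}\sigma_x$.

\begin{proposition}\label{ld}
Let $h=0$, $\beta>\beta_0>\beta_c$, $m\coloneqq m^*(\beta)$ and $m_0\coloneqq m^*(\beta_0)$. Let $\varepsilon>0$ satisfy $m-m_0\leq\varepsilon/8$. Then, for all large $R$ and every $D\subset B_R$,
\[
\mu\Big(\big|M_D-m|D|\big|\geq\varepsilon|B_R|\Big)\leq2\exp\Big(-\frac\varepsilon2m_0^2(\beta-\beta_0)\rho_R|B_R|\Big).
\]
\end{proposition}

\begin{proof}
Take $\Lambda\supset B_R$. For $b\geq\beta_0$ and $s\geq0$, let
\[
\mathcal Z(b,\pm s)\coloneqq\sum_\sigma\exp\big(-bH^+_{\Lambda,0}(\sigma)\pm sM_D\big),\qquad\Psi(b,s)\coloneqq\log\frac{\mathcal Z(b,s)}{\mathcal Z(b,-s)}.
\]
Let $a_x$ and $a'_x$ be the means of $\sigma_x$ in the measures with parameters $(b,s)$ and $(b,-s)$. Both equal $1$ outside $\Lambda$. By monotonicity, $m_0\leq a_x\leq1$ and $a'_x\leq a_x$. Hence $u_x\coloneqq1-a'_x/a_x$ is finitely supported and satisfies $u_x\geq a_x-a'_x\geq0$.

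Inequality \eqref{lebowitz} applies to these two measures, and it is an identity when one of the two sites lies outside $\Lambda$. Together with Lemma \ref{iso}, it gives
\[
\partial_b\Psi\geq\sum_{\{x,y\}}J_{xy}|a_xa'_y-a_ya'_x|=\sum_{\{x,y\}}J_{xy}a_xa_y|u_x-u_y|\geq m_0^2\rho_R\sum_{x\in D}(a_x-a'_x).
\]
On the other hand, $\partial_s\Psi=\sum_{x\in D}(a_x+a'_x)$. The terms $a'_x$ cancel in the combination
\[
\partial_s\Psi+\frac{1}{m_0^2\rho_R}\,\partial_b\Psi\geq2\sum_{x\in D}a_x\geq2m_0|D|.
\]
Put $t\coloneqq m_0^2(\beta-\beta_0)\rho_R$, and integrate along the segment from $(\beta_0,0)$ to $(\beta,t)$. Since $\Psi(\beta_0,0)=0$, we get $\Psi(\beta,t)\geq2m_0t|D|$. Letting $\Lambda\uparrow\Z^d$,
\begin{equation}\label{ratio}
\langle\e^{-tM_D}\rangle\leq\e^{-2m_0t|D|}\langle\e^{tM_D}\rangle.
\end{equation}

For $0\leq s\leq t$, the measure $\mu$ tilted by $\e^{sM_D}$ has magnetization at most $m(\beta,t/\beta)$ at every site. Integrating in $s$ gives $\log\langle\e^{tM_D}\rangle\leq t|D|\,m(\beta,t/\beta)$. As $R\to\infty$ we have $t\to0$, so $m(\beta,t/\beta)\leq m+\varepsilon/4$ for large $R$. Combined with \eqref{ratio} and $m-m_0\leq\varepsilon/8$, this yields
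\[
\big\langle\e^{\pm t(M_D-m|D|)}\big\rangle\leq\e^{t\varepsilon|D|/2}\leq\e^{t\varepsilon|B_R|/2}
\]
for both signs. Markov's inequality concludes the proof.
\end{proof}

The quantity that we need to control is
\[
\delta_R\coloneqq\limsup_{\Lambda\uparrow\Z^d}\PP_\Lambda(B_R\subset\U).
\]

\begin{corollary}\label{holes}
Suppose that $h>0$, or that $h=0$, $\beta>\beta_c$ and $(d,\alpha)\neq(1,2)$. Then there is $\gamma>0$ such that $\delta_R\leq\exp(-R^\gamma)$ for all large $R$. If $h=0$ and $(d,\alpha)=(1,2)$, then for every $p$ one has $\delta_R=O(R^{-p})$ provided that $\beta$ is large enough.
\end{corollary}

\begin{proof}
If $h>0$, the event $B_R\subset\U$ requires all edges from $B_R$ to $\gh$ to be closed. Conditioning on the parities gives $\delta_R\leq(\cosh\beta h)^{-2|B_R|}$.

Let $h=0$ and $\beta>\beta_c$. By \eqref{raoufi} we can choose $\beta_0\in(\beta_c,\beta)$ with $m-m_0\leq m^2/24$. We apply Proposition \ref{ld} with $\varepsilon=m^2/3$. Let $\sigma,\sigma'$ be independent with law $\mu$, and let $D_\pm\coloneqq\{x\in B_R:\sigma'_x=\pm1\}$. Use the proposition for $\sigma'$ on $B_R$ and, conditionally on $\sigma'$, for $\sigma$ on $D_+$ and on $D_-$. Outside these three deviation events,
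\[
\sum_{x\in B_R}\sigma_x\sigma'_x=M_{D_+}-M_{D_-}>m\big(|D_+|-|D_-|\big)-2\varepsilon|B_R|>(m^2-3\varepsilon)|B_R|=0.
\]
By Lemma \ref{basic}(d), for large $R$,
\begin{equation}\label{deltabound}
\delta_R\leq12\exp\Big(-\frac16m_0^4(\beta-\beta_0)\rho_R|B_R|\Big).
\end{equation}
If $d\geq2$, or if $d=1$ and $\alpha<2$, the claim follows from \eqref{regimes}. If $d=1$ and $\alpha>2$, then $\beta_c=\infty$ \cite{Ruelle} and there is nothing to prove.

Finally, let $(d,\alpha)=(1,2)$. Then $\beta_c<\infty$ \cite{FS}, and $m^*$ increases to a positive limit $m_\infty$. Fix $\beta_0>\beta_c$ with $m_\infty-m_0\leq m_0^2/24$. This single choice gives \eqref{deltabound} for every $\beta>\beta_0$, and $\rho_R|B_R|\approx\log R$.
\end{proof}

\subsection{Cluster Size Bounds}

For $e=\{u,v\}\subset\Z^d$, put $\lambda_e=\lambda_{uv}\coloneqq2\log\cosh(\beta J_{uv})$. Then $\lambda_{uv}\geq c\|u-v\|^{-2\alpha}$, and $\bar\lambda\coloneqq\sum_{v\neq0}\lambda_{0v}$ is finite. For $x\in\U$, the \emph{contact} of $\C_x$ with the ghost cluster is
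\[
T_x\coloneqq\sum_{u\in\C_x}\ \sum_{v\in\Lambda\setminus\U}\lambda_{uv}.
\]

\begin{lemma}\label{contact}
For every $x\in\Lambda$ and $\theta\in[0,1]$,
\[
\EE_\Lambda\Big[\exp\Big(\frac\theta2T_x-\theta^2\bar\lambda|\C_x|\Big)\one_{\{x\in\U\}}\Big]\leq1.
\]
\end{lemma}

\begin{proof}
Condition on the parities of both currents and on the states of the edges containing $\gh$. In this proof, $\EE$ denotes the conditional expectation. We can realize the remaining randomness with independent Poisson variables $X_e$, $e\subset\Lambda$, of means $\lambda_e$: the edge $e$ is open if one of the currents is odd on it or if $X_e\geq1$. For a set $F$ of edges contained in $\Lambda$,
\[
L_s(F)\coloneqq\prod_{e\in F}\exp\big(sX_e-(\e^s-1)\lambda_e\big)
\]
is the density of the law in which the means on $F$ are multiplied by $\e^s$.

For $S\subset\Lambda$, let $E(S)$ be the set of edges contained in $\Lambda$ that meet $S$. The event $\{\C_x=S\}$ depends only on $(X_e)_{e\in E(S)}$. Thus $\EE[L_{-\theta}(E(S))\one_{\{\C_x=S\}}]$ is the probability of this event when all the means are multiplied by $\e^{-\theta}$. Summing over $S$,
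\begin{equation}\label{tilt1}
\EE\big[L_{-\theta}(E(\C_x))\one_{\{x\in\U\}}\big]\leq1.
\end{equation}
Given $\U$, the variables $X_e$ with $e\subset\U$ keep their law, and for $x\in\U$ they determine $\C_x$. Let $E'\coloneqq\{e\in E(\C_x):e\subset\U\}$. The same argument, carried out inside $\U$, gives
\begin{equation}\label{tilt2}
\EE\big[L_\theta(E')\one_{\{x\in\U\}}\big]\leq1.
\end{equation}
When $x\in\U$, the edges of $E(\C_x)\setminus E'$ are closed. So $X_e=0$ on them, and their means add up to $T_x$. Therefore
\[
L_{-\theta}(E(\C_x))\,L_\theta(E')=\exp\Big((\e^\theta-1)T_x-2(\cosh\theta-1)\sum_{e\in E(\C_x)}\lambda_e\Big)\geq\exp\big(\theta T_x-2\theta^2\bar\lambda|\C_x|\big).
\]
Take square roots and apply the Cauchy--Schwarz inequality with \eqref{tilt1} and \eqref{tilt2}.
\end{proof}

We now pass to infinite volume. For a finite nonempty $S\subset\Lambda$, let $A(S)$ be the total weight of the pairs of sourceless currents inside $S$ whose open edges connect $S$. The probability that $S$ is a cluster equals
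\[
A(S)\,\Big\langle\exp\Big(-\beta\sum_{\{x,y\}\cap S\neq\emptyset}J_{xy}\sigma_x\sigma_y-\beta h\sum_{x\in S}\sigma_x\Big)\Big\rangle_\Lambda^2,
\]
because the expectation is the ratio between the current partition functions without and with the edges meeting $S$. The exponential is a continuous function of $\sigma$. Hence this probability has a translation-invariant limit $\pi(S)$ as $\Lambda\uparrow\Z^d$. In what follows, $S$ ranges over the finite sets containing $0$, and $\pi(\mathcal A)\coloneqq\sum_{S\in\mathcal A}\pi(S)$ for a family $\mathcal A$ of such sets.

\begin{proposition}\label{size}
For all real $n,r\geq1$ and all integers $R\geq1$,
\begin{align}
\pi(|S|>n)&\leq2\delta_R+\exp(-cnR^{-4\alpha}),\label{volume}\\
\pi(|S|\leq n,\ S\not\subset B_r)&\leq\beta n\sum_{\|v\|>r/n}J_{0v}\langle\sigma_0;\sigma_v\rangle.\label{diameter}
\end{align}
Moreover, if $\delta_R\to0$, then
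\begin{equation}\label{tv}
\lim_{\Lambda\uparrow\Z^d}\sum_S|\PP_\Lambda(\C_0=S)-\pi(S)|=0.
\end{equation}
\end{proposition}

\begin{proof}
We average over the starting point. Set
\[
\Av(\mathcal A)\coloneqq\limsup_{N\to\infty}\frac1{|B_N|}\sum_{x\in B_N}\PP_{B_N}(x\in\U,\ \C_x-x\in\mathcal A).
\]
All but a vanishing fraction of the points of $B_N$ are at distance more than $\sqrt N$ from its complement. By translation covariance, $\Av(\mathcal A)=\pi(\mathcal A)$ for every finite family $\mathcal A$, and so $\pi\leq\Av$ in general. It suffices to prove \eqref{volume} and \eqref{diameter} with $\Av$ in place of $\pi$.

Let $\Lambda=B_N$, and call $y\in\Lambda$ \emph{bad} if $(y+B_R)\cap\Lambda\subset\U$. The expected fraction of bad points is at most $\delta_R+o(1)$. The clusters in which more than half of the points are bad contain, altogether, at most twice as many points as there are bad points. They contribute at most $2\delta_R$.

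If $x\in\U$ and at least half of the points of $\C_x$ are not bad, then $T_x\geq\lambda_R|\C_x|/2$, where $\lambda_R\coloneqq\min_{0<\|z\|\leq R}\lambda_{0z}\geq cR^{-2\alpha}$. Lemma \ref{contact} with $\theta=\lambda_R/(8\bar\lambda)$ gives
\[
\PP_\Lambda\big(x\in\U,\ |\C_x|>n,\ T_x\geq\lambda_R|\C_x|/2\big)\leq\exp\big(-n\lambda_R^2/(64\bar\lambda)\big).
\]
This proves \eqref{volume}.

If $x\in\U$, $|\C_x|\leq n$ and $\C_x\not\subset x+B_r$, then $\C_x$ contains an open edge of length greater than $r/n$. Each such edge accounts for at most $n$ points $x$. By Lemma \ref{basic}(c), the expected number of these points is at most
\[
\beta n\sum_{u\in\Lambda}\ \sum_{v\in\Lambda,\ \|v-u\|>r/n}J_{uv}\langle\sigma_u;\sigma_v\rangle_\Lambda.
\]
Divide by $|\Lambda|$ and use dominated convergence to obtain \eqref{diameter}.

Finally, by Lemma \ref{basic}(a), the family of all $S$ has $\Av=1-m(\beta,h)^2$. This number is also the limit of $\sum_S\PP_\Lambda(\C_0=S)$. The family $\{S\subset B_r\}$ is finite and $\Av$ is subadditive. Therefore
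\[
\pi(S\subset B_r)\leq1-m(\beta,h)^2\leq\pi(S\subset B_r)+2\delta_R+\exp(-cnR^{-4\alpha})+\beta n\sum_{\|v\|>r/n}J_{0v}.
\]
Let $r\to\infty$, then $n\to\infty$, then $R\to\infty$. The total mass of $\pi$ is $1-m(\beta,h)^2$, and Scheff\'e's lemma gives \eqref{tv}.
\end{proof}

\section{Decay of Correlations}

Fix the following numbers, which depend only on $d$ and $\alpha$:
\[
\kappa\coloneqq\frac{\alpha-d}2,\qquad\eta\coloneqq\frac{\kappa}{2+\alpha+\kappa},\qquad k\coloneqq1+\frac{2\alpha}\eta.
\]
From Section 2 we only need the condition
\begin{equation}\label{condition}
\delta_R=O\big(R^{-5\alpha(k+1)}\big).
\end{equation}
Under this condition, \eqref{volume} with $R=\lfloor n^{1/(5\alpha)}\rfloor$ gives $\pi(|S|>n)\leq Cn^{-k-1}$. Consequently,
\begin{equation}\label{moment}
\sum_{|S|>n}|S|\,\pi(S)\leq Cn^{-k}\qquad(n\geq1).
\end{equation}
By \eqref{tv} and translation covariance, $q_\Lambda(u,v)$ converges to $q(v-u)$, where $q(x)\coloneqq\pi(x\in S)^{1/2}$. Lemma \ref{basic}(b) gives $0\leq\langle\sigma_0;\sigma_x\rangle\leq q(x)$.

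The bound \eqref{moment} shows at once that $q$ is square-summable. The next proposition upgrades this to summability. The gain comes from \eqref{diameter}: a long edge inside $\U$ costs its coupling and also a truncated correlation between its endpoints.

\begin{proposition}\label{summable}
Assume \eqref{condition}. Then, for all $r\geq1$,
\[
\sum_{\|x\|>r}q(x)\leq Cr^{-\kappa}.
\]
In particular, $\chi<\infty$.
\end{proposition}

\begin{proof}
Let $s(r)\coloneqq\sum_{\|x\|>r}q(x)^2$. Then $s(r)\leq\sum_{S\not\subset B_r}|S|\pi(S)$, which is finite by \eqref{moment}. For $1\leq n\leq r$, split this sum according to whether $|S|>n$. By \eqref{moment}, \eqref{diameter} and the Cauchy--Schwarz inequality,
\[
s(r)\leq Cn^{-k}+\beta n^2\sum_{\|v\|>r/n}J_{0v}\,q(v)\leq Cn^{-k}+Cn^2(r/n)^{d/2-\alpha}s(r/n)^{1/2}.
\]
Fix $r_0\geq1$ and put $Q\coloneqq\sup_{1\leq r\leq r_0}r^\alpha s(r)<\infty$. For $1\leq r\leq r_0$, the choice $n=r^\eta$ yields
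\[
r^\alpha s(r)\leq Cr^{\alpha-\eta k}+Cn^{2+\alpha+\kappa}r^{-\kappa}Q^{1/2}\leq C+CQ^{1/2}.
\]
Thus $Q$ is bounded independently of $r_0$, that is, $s(r)\leq Cr^{-\alpha}$. By Cauchy--Schwarz again,
\[
\sum_{r<\|x\|\leq2r}q(x)\leq Cr^{d/2}s(r)^{1/2}\leq Cr^{-\kappa}.
\]
Summing over dyadic scales finishes the proof.
\end{proof}

\subsection{The two-point function}

The next lemma says that a correlation needs either a large cluster or a long edge. The second half of its proof is the chain rule for backbones of \cite{Aizenman,AF}.

\begin{lemma}\label{longedge}
For arbitrary nonnegative couplings, distinct $x,y\in\Lambda$ and real $n\geq1$,
\[
\langle\sigma_x;\sigma_y\rangle_\Lambda\leq\PP_\Lambda(x\in\U,\ |\C_x|>n)^{1/2}+\sum_{\substack{u,v\in\Lambda,\ \|u-x\|\leq\|x-y\|\\\|u-v\|\geq\|x-y\|/n}}q_\Lambda(x,u)\,K_{uv}\,q_\Lambda(v,y).
\]
\end{lemma}

\begin{proof}
Fix $S\subset\Lambda$ containing $x$ and $y$, and let $E$ be the set of edges contained in $S$. Write
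\[
G_S(x,y)=Z_E(xy)/Z_E(\emptyset)=G^>_S+G^\leq_S,
\]
according to whether the cluster of $x$ in the single current with sources $xy$ has more than $n$ vertices or not. Both terms are set to zero if $S$ does not contain $x$ and $y$.

Adding a second current can only enlarge a cluster. Squaring $G^>_S$ and applying \eqref{switch} inside $S$, with $A=\emptyset$ and $B=xy$, we get
\[
(G^>_S)^2\leq\PP_\Lambda(|\C_x|>n\mid\U=S)
\]
whenever the conditioning has positive probability. Hence $\EE_\Lambda[G^>_\U]$ is at most the first term in the statement.

To bound $G_S^\leq$, fix an order on $E$. To a current with sources $xz$ we associate a walk from $x$, as follows. At the present vertex, inspect in increasing order the incident edges that have not been inspected before, until one with odd current is found, and cross it. Stop on first reaching $z$. By parity, there is an edge to cross at every vertex other than $z$. No edge is crossed twice, so the walk ends at $z$.

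Let $\mathcal W(u)$ be the set of walks from $x$ that end at their first visit to $u$ and never cross an edge that this rule would have inspected at an earlier step. Each $\omega\in\mathcal W(u)$ determines the set $\bar\omega$ of inspected edges. A current with sources $xu$ produces $\omega$ exactly when it is odd on $\omega$ and even on $\bar\omega\setminus\omega$. Its restriction to $E\setminus\bar\omega$ is then an arbitrary sourceless current. Thus
\begin{equation}\label{backbone}
Z_E(xu)=\sum_{\omega\in\mathcal W(u)}a(\omega)Z_{E\setminus\bar\omega}(\emptyset),\qquad a(\omega)\coloneqq\prod_{e\in\omega}\sinh K_e\prod_{e\in\bar\omega\setminus\omega}\cosh K_e.
\end{equation}

Consider the currents with sources $xy$ whose walk makes a step from $u$ to $v$. Up to its first visit to $u$, the walk is some $\omega\in\mathcal W(u)$, and $\{u,v\}\notin\bar\omega$. The restriction of the current to $E\setminus\bar\omega$ has sources $uy$ and is positive on $\{u,v\}$. Lowering it by one on this edge is an injective operation. It changes the sources to $vy$, and the old weight is at most $K_{uv}$ times the new one. By the Griffiths inequality and \eqref{backbone}, the total weight of these currents is at most
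\[
\sum_{\omega}a(\omega)K_{uv}Z_{E\setminus\bar\omega}(vy)\leq\sum_{\omega}a(\omega)Z_{E\setminus\bar\omega}(\emptyset)K_{uv}G_S(v,y)=Z_E(\emptyset)\,G_S(x,u)K_{uv}G_S(v,y).
\]

If the cluster of $x$ has at most $n$ vertices, the walk must make a step of length at least $\|x-y\|/n$. The first such step starts within distance $\|x-y\|$ of $x$, since its starting point is joined to $x$ by a path of fewer than $n$ shorter steps. Therefore
\[
G_S^\leq\leq\sum_{u,v}G_S(x,u)K_{uv}G_S(v,y),
\]
with $u,v$ as in the statement. Set $S=\U$, take expectations, and use Cauchy--Schwarz and Lemma \ref{basic}(b).
\end{proof}

The leading term comes from the edges joining a neighborhood of $0$ to a neighborhood of $x$. For an integer $r\geq1$ and $\|x\|>2r$, let $\langle\cdot\rangle^{r,x}$ be the plus state in which the couplings between $B_r$ and $x+B_r$ are set to zero. Explicitly,
\[
\langle f\rangle^{r,x}=\frac{\langle f\e^{-W}\rangle}{\langle\e^{-W}\rangle},\qquad W\coloneqq\beta\sum_{u,v\in B_r}J_{u,x+v}\,\sigma_u\sigma_{x+v}.
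\]
Put $\chi_r(f)\coloneqq\sum_{u\in B_r}\langle f;\sigma_u\rangle$ and $\chi_r\coloneqq\chi_r(\sigma_0)$.

\begin{lemma}\label{direct}
For all $\beta>0$, $h\geq0$, $r\geq1$ and all local functions $f,g$,
\[
\lim_{|x|\to\infty}\frac{\langle f;\tau_xg\rangle-\langle f;\tau_xg\rangle^{r,x}}{J_{0x}}=\beta\,\chi_r(f)\,\chi_r(g).
\]
\end{lemma}

\begin{proof}
We may assume that $\langle f\rangle=\langle g\rangle=0$. For fixed $r$ we have $\|W\|_\infty=O(J_{0x})$. Hence
\[
\langle F\rangle^{r,x}=\langle F\rangle-\langle F;W\rangle+O\big(\|F\|_\infty J_{0x}^2\big)
\]
for every bounded $F$. In particular, $\langle f\rangle^{r,x}\langle\tau_xg\rangle^{r,x}=O(J_{0x}^2)$. The numerator in the statement is therefore
\[
\beta\sum_{u,v\in B_r}J_{u,x+v}\,\langle f\,\tau_xg;\sigma_u\sigma_{x+v}\rangle+O(J_{0x}^2).
\]
By mixing, $\langle f\,\tau_xg;\sigma_u\sigma_{x+v}\rangle\to\langle f\sigma_u\rangle\langle g\sigma_v\rangle$. Since $J_{u,x+v}/J_{0x}\to1$, the result follows.
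\end{proof}

\begin{theorem}\label{main}
Let $d\geq1$ and $\alpha>d$, and let the interaction satisfy \eqref{interaction}. Let $\beta>0$, and assume one of the following:
\begin{enumerate}[(i)]
\item $h\neq0$;
\item $h=0$, $\beta\neq\beta_c$ and $(d,\alpha)\neq(1,2)$;
\item $h=0$, $(d,\alpha)=(1,2)$, and either $\beta<\beta_c$ or $\beta$ is large enough.
\end{enumerate}
Then $0<\chi<\infty$ and
\[
\lim_{|x|\to\infty}\frac{\langle\sigma_0;\sigma_x\rangle^+_{\beta,h}}{J_{0x}}=\beta\chi^2.
\]
\end{theorem}

\begin{proof}
We always have $\chi\geq1-m(\beta,h)^2>0$. For $h=0$ and $\beta<\beta_c$, finiteness of $\chi$ is proved in \cite{ABF}. The asymptotics is then the result of \cite{NS}, and it is the case of cluster weight $2$ in the main theorem of \cite{Aoun}. The hypotheses of that theorem follow from \eqref{interaction}, and its inverse temperature is twice ours.

In all other cases, Corollary \ref{holes} gives \eqref{condition}, so $\chi<\infty$ by Proposition \ref{summable}. We claim that
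\begin{equation}\label{remainder}
\limsup_{|x|\to\infty}\frac{\langle\sigma_0;\sigma_x\rangle^{r,x}}{J_{0x}}\leq Cr^{-\kappa},
\end{equation}
with $C$ independent of $r$.

Let $\widetilde K$ be the couplings of the modified model. Its double current is $\PP_\Lambda$ conditioned on all edges between $B_r$ and $x+B_r$ being closed. By Lemma \ref{basic}(c), this event has probability at least $1/2$ for large $|x|$, uniformly in $\Lambda$. Probabilities in the modified model are thus at most twice the original ones.

Apply Lemma \ref{longedge} to the modified model, with $n=\|x\|^\eta$, and let $\Lambda\uparrow\Z^d$. The sum over $u$ is finite, and the sum over $v$ is dominated by the summable couplings. Using \eqref{tv} and \eqref{moment}, we obtain
\begin{equation}\label{three}
\langle\sigma_0;\sigma_x\rangle^{r,x}\leq Cn^{-k/2}+2\sum_{\|u-v\|\geq\|x\|/n}q(u)\,\widetilde K_{uv}\,q(x-v).
\end{equation}
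The first term is $o(\|x\|^{-\alpha})$, because $\eta k>2\alpha$. We split the sum into two parts.

Suppose first that $\|u\|>\|x\|/4$ or $\|x-v\|>\|x\|/4$. We bound $\widetilde K_{uv}$ by $Cn^\alpha\|x\|^{-\alpha}$. By Proposition \ref{summable}, these pairs contribute at most $C\|x\|^{\eta\alpha-\kappa-\alpha}$. This is $o(\|x\|^{-\alpha})$, because $\eta\alpha<\kappa$.

For the remaining pairs, $\|u-v\|\geq\|x\|/2$, so $\widetilde K_{uv}\leq C\|x\|^{-\alpha}$. Moreover, $\widetilde K_{uv}=0$ unless $u\notin B_r$ or $x-v\notin B_r$. By Proposition \ref{summable}, these pairs contribute at most $Cr^{-\kappa}\|x\|^{-\alpha}$. This proves \eqref{remainder}.

Since $\langle\sigma_0;\sigma_x\rangle^{r,x}\geq0$, Lemma \ref{direct} and \eqref{remainder} give
\begin{equation}\label{sandwich}
\beta\chi_r^2\leq\liminf_{|x|\to\infty}\frac{\langle\sigma_0;\sigma_x\rangle}{J_{0x}}\leq\limsup_{|x|\to\infty}\frac{\langle\sigma_0;\sigma_x\rangle}{J_{0x}}\leq\beta\chi_r^2+Cr^{-\kappa}.
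\end{equation}
Let $r\to\infty$.
\end{proof}

\begin{remark}\label{critical}
The first inequality in \eqref{sandwich} uses only Lemma \ref{direct}, so it holds for all $\beta$ and $h$. Hence $\langle\sigma_0;\sigma_x\rangle/J_{0x}\to\infty$ whenever $\chi=\infty$. If $m^*(\beta_c)=0$, then $\chi(\beta_c,0)=\sum_x\langle\sigma_0\sigma_x\rangle^+_{\beta_c,0}$, which is infinite \cite{ABF,DT}. Aizenman, Duminil-Copin and Sidoravicius \cite{ADS} proved that $m^*(\beta_c)=0$ for $J_{xy}=J/|x-y|_1^\alpha$ when $d\geq3$ or $\alpha<2d$. For these models, a bound of order $J_{xy}$ therefore holds if and only if $(\beta,h)\neq(\beta_c,0)$.
\end{remark}

\begin{proof}[Proof of Corollary \ref{local}]
We use a standard consequence of FKG \cite{Leb72,Newman}. Let $\hat f\coloneqq\|f\|_\infty\sum_{a\in\supp f}\sigma_a$, and define $\hat g$ in the same way. The functions $\hat f\pm f$ and $\hat g\pm g$ are increasing. Expanding their covariances gives $|\langle f;g\rangle|\leq\langle\hat f;\hat g\rangle$ in every state satisfying FKG. Taking $g=\sigma_u$ and summing over $u$, we see that $\chi(f)$ converges absolutely.

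In the state $\langle\cdot\rangle^{r,x}$, the same inequality gives
\[
|\langle f;\tau_xg\rangle^{r,x}|\leq\|f\|_\infty\|g\|_\infty\sum_{a\in\supp f}\ \sum_{b\in\supp g}\langle\sigma_a;\sigma_{x+b}\rangle^{r,x}.
\]
By Theorem \ref{main} and Lemma \ref{direct},
\[
\lim_{|x|\to\infty}\frac{\langle\sigma_a;\sigma_{x+b}\rangle^{r,x}}{J_{0x}}=\beta\big(\chi^2-\chi_r(\sigma_a)\chi_r(\sigma_b)\big),
\]
and the right-hand side tends to zero as $r\to\infty$. Thus $\limsup_{|x|\to\infty}|\langle f;\tau_xg\rangle^{r,x}|/J_{0x}$ tends to zero as $r\to\infty$. Apply Lemma \ref{direct} to $f$ and $g$, and let $r\to\infty$.
\end{proof}

\section{Concluding Remarks}

For $d\geq2$ and $\alpha>d$, we have determined the asymptotics of the truncated two-point function everywhere except at the critical point. The finiteness of $\chi$ has a further consequence. By Newman's central limit theorem for FKG systems \cite{Newman}, the block magnetization in the plus state has Gaussian fluctuations with variance $\chi$ per site for every $\beta>\beta_c$.

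Three questions are not answered here. The first concerns the point $(\beta_c,0)$ itself, where Remark \ref{critical} needs $m^*(\beta_c)=0$. The result of \cite{ADS} does not supply this for $d=2$ and $\alpha\geq4$, nor for general interactions satisfying \eqref{interaction}. The second is the exact decay exponent for $d=1$ and $\alpha=2$ in the intermediate phase of \cite{IN}, together with the extent of that phase. The third concerns higher truncated correlations. At low temperatures, cluster expansions control them as well \cite{ABMRW,BC}. It would be interesting to obtain such bounds, and the analyticity of the free energy in $\beta$, in the whole ordered phase.

\end{document}
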